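\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PS}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\title{Shafarevich dimension under deformation\\ and reduction modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

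\begin{document}
\maketitle

\begin{abstract}
We show that the dimension of the Shafarevich variety attached to the prime-to-$p$ fundamental group is constant in smooth projective families, in equal and in mixed characteristic. The same is true for every $\ell$-adic local system on a smooth projective family whose base is of finite type over $\Z$ or over a field. As a consequence, almost all reductions of a complex projective manifold with a generically large local system have generically large fundamental group, and so are not uniruled. Examples show that the assumptions on the primes and on the base cannot be dropped.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to show that the Shafarevich dimension of a smooth projective variety is unchanged by deformation and by good reduction, as long as one uses only covers of degree prime to the residue characteristics. There is no restriction on the dimension or on the fundamental group.

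Let $X$ be a smooth projective variety over an algebraically closed field, and let $\rho\colon\pi_1(X)\to G$ be a continuous homomorphism from its \'etale fundamental group to a profinite group. A subvariety has \emph{finite monodromy} if the fundamental group of its normalisation has finite image in $G$. The \emph{Shafarevich dimension} $\sd(X,\rho)$ is the smallest codimension of a subvariety with finite monodromy through the geometric generic point of $X$. It is the dimension of the Shafarevich variety of Koll\'ar \cite{Kol93,Kol95}; the K\"ahler counterpart is due to Campana \cite{Cam94}. If $\sd(X,\rho)=\dim X$, then $\rho$ is \emph{generically large}. For a set of primes $\LL$, we write $\sd_\LL(X)$ when $G$ is the maximal pro-$\LL$ quotient of $\pi_1(X)$.

By Grothendieck's specialisation theorem \cite[Exp.~X]{SGA1}, this quotient is constant in a smooth projective family if the primes in $\LL$ are invertible on the base. However, a special fibre may be covered by subvarieties which do not exist on the generic fibre. Thus it is only clear that the Shafarevich dimension cannot go up under specialisation.

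\medskip

Earlier work on the opposite inequality concerns complex families and the topological fundamental group. De Oliveira, Katzarkov and Ramachandran \cite{OKR02} conjectured that generic largeness is stable under small deformations, and Campana and Claudon conjectured that the Shafarevich dimension is a deformation invariant. Surfaces and certain families of threefolds are treated in \cite{Cla10}. Stability under small deformations in the presence of a generically large complex local system is proved in \cite{DMW24}. These proofs are transcendental. We are not aware of a general result in positive or mixed characteristic, where new covering families are common: a surface of general type can have a unirational good reduction \cite{Shi74}.

\subsection*{The fundamental group}

Our main result solves the invariance problem for the \'etale fundamental group over an arbitrary base.

\begin{thmA}\label{thm:A}
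Let $\XX\to S$ be a smooth projective morphism with geometrically connected fibres to a connected noetherian scheme, and let $\LL$ be a set of primes invertible on $S$. Then $\sd_\LL(\XX_{\bar s})$ does not depend on the geometric point $\bar s$ of $S$.
\end{thmA}

The condition on $\LL$ is necessary, see Example \ref{exa:wild}. Over $\C$, Theorem \ref{thm:A} gives the conjectures above for projective families with residually finite fundamental group; we do not consider infinite topological covers. In mixed characteristic it has the following consequence.

\begin{thmA}\label{thm:B}
Let $X$ be a smooth complex projective variety with a generically large representation $\pi_1^{\rm top}(X)\to\mathrm{GL}_r(\C)$. Let $\XX\to S$ be a model of $X$ over a finitely generated subring of $\C$. Then every geometric fibre over some dense open subset of $S$ has generically large \'etale fundamental group. In particular, it is not uniruled, even inseparably.
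\end{thmA}

\subsection*{Local systems}

For a single quotient of the fundamental group, invariance fails over a formal disc, see Example \ref{exa:local}. It holds when the base is global.

\begin{thmA}\label{thm:C}
Let $S$ be a connected scheme of finite type over $\Z$ or over a field, and let $\XX\to S$ be smooth and projective with geometrically connected fibres. Let $\rho\colon\pi_1(\XX)\to G$ be continuous, where $G$ has an open pro-$\LL$ subgroup for a set $\LL$ of primes invertible on $S$. Then $\sd(\XX_{\bar s},\rho)$ does not depend on $\bar s$.
\end{thmA}

This applies to every lisse $\overline\Q_\ell$-sheaf on $\XX$ with $\ell$ invertible on $S$. For sheaves of geometric origin, it says that the rank of the period map can be read off from any one good reduction.

\begin{thmA}\label{thm:D}
Let $S$ be an open subscheme of the spectrum of the ring of integers of a number field $K\subseteq\C$, and let $\XX\to S$ be as above. Let $g\colon\mathcal V\to\XX$ be smooth and projective, and let $d$ be the dimension of the image of the period map of $R^ig_*\Z$ on $\XX_\C$. Then
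$$\sd(\XX_{\bar s},R^ig_*\Q_\ell)=d$$
for every closed point $s\in S$ and every prime $\ell$ invertible at $s$.
\end{thmA}

\subsection*{Sketch of the proof}

One reduces to a variety $X$ over a number field or a function field, with smooth reduction $X_0$ at one place. Assume for simplicity that $X$ has generically large fundamental group, while $X_0$ has a fibration whose general fibre $F$ is positive dimensional and has finite monodromy. On a high cover $Y\to X$, the sections of an ample line bundle generate many jets, so there is a non-zero Wronskian determinant of large size. On the other hand, the normal bundle of $F$ in the total space is an extension of trivial bundles. Hence the infinitesimal neighbourhoods of $F$ carry few sections, and the determinant vanishes to a high order along $X_0$. Over a function field, this contradicts the product formula.

Over a number field, the primes dividing $N=\deg(Y/X)$ cost a factor $\log N$, and the number of jets may grow too slowly to compensate for it. In that case we show that $Y$ is fibred by subvarieties whose degree is bounded by a power of $\log N$. The determinant estimate then implies that these fibres have irreducible reduction, which contains $F$. We repeat the argument along the new fibration and conclude by induction on the dimension of the fibres.

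The estimate is an instance of the determinant method of Bombieri--Pila and Heath-Brown \cite{BP89,HB02}, and is close to Bost's algebraicity criteria \cite{Bos01}. That method was applied on \'etale covers, in order to count integral points, in \cite{ELV23,BM24}. The comparison between sections on a cover and sections on a formal neighbourhood comes from the weak Lefschetz theorems of \cite{Nor83,NR98}.

\subsection*{Outline of the paper}

Section \ref{sec:prelim} contains definitions and auxiliary results. In Section \ref{sec:moderate} we construct the fibrations and bound the number of jets from below. The upper bound is proved in Section \ref{sec:det}. In Section \ref{sec:spec} we combine the two bounds and prove Theorems \ref{thm:A}--\ref{thm:D}. The examples are in Section \ref{sec:ex}.

\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim} and \ref{sec:moderate}, $X$ is a smooth projective variety of dimension $n$ over an algebraically closed field $k$, and $L$ is a very ample line bundle on $X$. Pullbacks of $L$ are also denoted by $L$. A \emph{cover} is a connected finite \'etale Galois cover.

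We fix a sufficiently large algebraically closed field $\Omega\supseteq k$. The \emph{locus} of a point of $X(\Omega)$ over an algebraically closed subfield is the smallest subvariety of $X_\Omega$ which contains the point and is defined over that subfield. A point is \emph{generic} if its locus over $k$ is $X_\Omega$.

The \emph{degree} of a closed subset is the sum of the degrees of its irreducible components. If $H$ is ample and $Z'$ is the common zero set of some sections of $H^d$, then cutting by one section at a time gives
\begin{equation}\label{eq:bezout}
\deg_H(Z\cap Z')\leq d^{\dim Z}\deg_H Z
\end{equation}
for every closed subset $Z$. The letter $C$ denotes positive constants, which may change from line to line.

\subsection{Finite monodromy}

Since $\pi_1(X)$ is topologically finitely generated, the image of $\rho$ is the Galois group of a \emph{tower} of covers $\dots\to Y_2\to Y_1\to X$. A subvariety of $X_\Omega$ has finite monodromy if and only if the irreducible components of its preimages in the $Y_j$ have bounded degree.

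\begin{lem}\label{lem:special}
\begin{enumerate}
\item[\rm (i)] The Shafarevich dimension does not increase when $X$ and the tower specialise to a smooth projective variety and a tower of covers of it.
\item[\rm (ii)] Through a generic point $x$ there is a subvariety with finite monodromy and of codimension $\sd(X,\rho)$ which is defined over $\overline{k(x)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z$ have finite monodromy. Along a valuation, a component of its preimage in $Y_j$ specialises to a cycle of the same degree, whose support maps onto the specialisation of $Z$. Hence every component of the latter has finite monodromy. For (i), apply this to a subvariety through a generic point whose specialisation is generic. For (ii), specialise the field of definition of $Z$ to $\overline{k(x)}$.
\end{proof}

It is clear from the definition that the Shafarevich dimension is not affected by extending $k$, or by replacing $X$ by a cover and restricting $\rho$.

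\subsection{Fibrations}

A \emph{fibration} of $X$ is a subfield $k\subseteq E\subseteq k(X)$ which is algebraically closed in $k(X)$. A generic point $x$ embeds $E$ into $\Omega$, and the \emph{fibre} $X_E(x)$ is the locus of $x$ over $\overline E$. This is the closure of the geometric generic fibre of the rational map defined by $E$, with its reduced structure. The field $E$ consists of the functions which are constant on $X_E(x)$. If $y$ is a point above $x$ on a cover $Y$, we write $Y_E(y)$ for the full preimage of $X_E(x)$.

The fibration is \emph{proper} if all functions in $E$ are regular along $X_E(x)$. Equivalently, it is given by a proper morphism on a dense open subset of $X$. In this case, for a transcendence basis $u$ of $E$, the fibre is a connected component of the set $\{u=u(x)\}$, taken in the domain of definition of $u$.

Let $\Sigma_E\subseteq X\times X$ be the subvariety whose fibre over $x$ is $X_E(x)$. If $E$ is proper, then the fibre of $\Sigma_E$ over any point of $X_E(x)$ is contained in $X_E(x)$.

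Generic fibres can be non-reduced in positive characteristic, and we need to control their multiplicity.

\begin{lem}\label{lem:equations}
Let $E\subseteq E'$ be proper fibrations, and let $u$ be a transcendence basis of $E$. There is a transcendence basis $z$ of $E'$ over $E$ such that the component of the scheme $\{u=u(x),\,z=z(x)\}$ supported on $X_{E'}(x)$ has degree at most $C(\deg\Sigma_{E'})^n$. Here $C$ depends only on $X$, $L$ and $u$.
\end{lem}

\begin{proof}
Set $\delta=\deg\Sigma_{E'}$, computed with respect to $L\boxtimes L$. Choose a linear section $\Pi$ of $X$ over $k$ which meets $X_{E'}(x)$ in a non-empty finite set, and let $x'$ be a point of this set. Since $E'$ is proper, the fields $k(x')$ and $E'$ have the same algebraic closure. The locus of $(x,x')$ over $k$ is a component of $\Sigma_{E'}\cap(X\times\Pi)$, so it has degree at most $\delta$ by \eqref{eq:bezout}.

Let $\lambda$ be a ratio of homogeneous coordinates which is defined at $x'$. The locus of $(x,\lambda(x'))$ is a prime divisor in $X\times\PS^1$, whose general fibre over $\PS^1$ has degree at most $\delta$. Therefore the coefficients of the minimal polynomial of $\lambda(x')$ over $k(X)$ have polar divisors of degree at most $\delta$. They are algebraic over $E'$, hence belong to $E'$. As $\lambda$ varies, they generate a subfield over which $E'$ is algebraic, and we choose $z$ among them.

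An effective divisor of degree $d$ on $X_\Omega$ coincides near $x$ with a hypersurface section of degree $d$: push it forward and pull it back by a general linear projection to $\PS^n$. We apply this to the divisors $u_i=u_i(x)$ and $z_i=z_i(x)$, which meet properly at $x$, and conclude by B\'ezout's theorem.
\end{proof}

\subsection{Uniform vanishing}

The next lemma is proved in the same way as Fujita's vanishing theorem \cite{Fuj83}.

\begin{lem}\label{lem:vanishing}
Let $M$ be a smooth projective variety, $H$ an ample line bundle and $\mathcal F$ a coherent sheaf on $M$. There is an integer $m_1$ such that $H^i\big(M',\pi^*(\mathcal F\otimes H^m)\big)=0$ for all finite \'etale maps $\pi\colon M'\to M$, all $i>0$ and all $m\geq m_1$.
\end{lem}

\begin{proof}
We use descending induction on $i$, for all $\mathcal F$ at once. Every $\mathcal F$ is a quotient of a sum of twists of $\omega_M$, so it suffices to treat $\mathcal F=\omega_M$. In characteristic zero, this is Kodaira vanishing. In characteristic $p$, the trace map $F_*\omega_M\to\omega_M$ of Frobenius is surjective and compatible with \'etale pullback. By the induction hypothesis for its kernel, the map
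$$H^i(M',\omega_{M'}\otimes H^{pm})\to H^i(M',\omega_{M'}\otimes H^m)$$
is surjective for all $m$ above a bound independent of $M'$. Now iterate and apply Serre vanishing on $M'$.
\end{proof}

\subsection{Taylor expansions}

Let $F$ be a field with a non-archimedean absolute value. A \emph{Taylor map} is a ring homomorphism
$$T\colon F\to F[[\xi_1,\dots,\xi_a]],\qquad T\varphi=\sum_\alpha\partial^{[\alpha]}\varphi\cdot\xi^\alpha,$$
with $\partial^{[0]}\varphi=\varphi$. It extends uniquely to separable algebraic extensions. We say that $T$ \emph{has radius} $\varrho$ if $|\partial^{[\alpha]}\varphi|\,\varrho^{|\alpha|}\leq|\varphi|$ for all $\varphi$ and $\alpha$. Estimates of the following kind go back to \cite{DR79}.

\begin{lem}\label{lem:radius}
Assume that $T$ has radius $\varrho$ on $F$. Let $F'/F$ be a finite separable extension, with an extension of the absolute value.
\begin{enumerate}
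\item[\rm (i)] $T$ has some positive radius on $F'$.
\item[\rm (ii)] If $F'/F$ is unramified, or is generated by elements $\theta$ with $T\theta=\theta$, then $T$ has radius $\varrho$ on $F'$.
\item[\rm (iii)] If $F'/F$ is Galois of degree $N$ and $F$ contains a primitive $N$-th root of unity, then $T$ has radius $\varrho|N|^2$ on $F'$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $F$ is complete. For $\varrho'<\varrho$, let $\|\cdot\|$ be the Gauss norm on the algebra of power series converging on the closed polydisc of radius $\varrho'$. Then
\begin{equation}\label{eq:close}
\|T\varphi-\varphi\|\leq|\varphi|\,\varrho'/\varrho\quad\text{for }\varphi\in F.
\end{equation}
Suppose that $T$ maps a set of generators of $F'/F$ into this algebra. Then $\varphi\mapsto\|T\varphi\|$ is an absolute value on $F'$ extending that of $F$. It therefore equals the given one, and $T$ has radius $\varrho'$ on $F'$.

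If $\theta$ has minimal polynomial $P$, then $T\theta$ is the root of $TP$ with constant term $\theta$. By \eqref{eq:close} and Newton's lemma, it converges when $\varrho'$ is small. It converges for all $\varrho'<\varrho$ if $P$ has integral coefficients and $|P'(\theta)|=1$. This gives (i) and (ii).

For (iii), we may assume by (ii) that the Galois group equals the inertia group, which is solvable. So we may assume that $N$ is prime and that $F'=F(\theta)$ with $\theta^N=\varphi\in F$. Then $T\theta=\theta\,(T\varphi/\varphi)^{1/N}$, and this converges for $\varrho'<\varrho|N|^2$, again by \eqref{eq:close} and Newton's lemma.
\end{proof}

\section{Subvarieties of moderate degree}\label{sec:moderate}

For a cover $Y\to X$ with group $G$, set $P_Y=(Y\times Y)/G$. This variety is finite and \'etale over $X\times X$, and it contains the diagonal $\Delta\simeq X$. Degrees on $P_Y$ are computed with respect to the pullback $H$ of $L\boxtimes L$.

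A \emph{correspondence} is a closed subset $R\subseteq P_Y$ containing $\Delta$. For $y\in Y(\Omega)$ we write
$$R(y)=\{y'\mid [y,y']\in R\}\subseteq Y_\Omega.$$
From now on $x$ is a generic point of $X$, and $y$ is a point above it on the cover under consideration. We have $\deg R(y)\leq\deg R$. If $R$ is irreducible of dimension $n+e$, then the components of $R(y)$ are conjugate over $k(x)$. Hence they all have dimension $e$, have the same degree and contain $y$.

The composition $R\circ R'$ of two correspondences is the image of $R'\times_XR$ under a projection $Y^3/G\to P_Y$. Taking this image does not increase the degree, so \eqref{eq:bezout} gives
\begin{equation}\label{eq:composition}
\deg(R\circ R')\leq 2^{4n}\deg R\cdot\deg R'.
\end{equation}

Correspondences of small degree come from two sources.

\begin{lem}\label{lem:bounded}
Let $F\subseteq X_\Omega$ be a subvariety through $x$, defined over $\overline{k(x)}$, with finite monodromy in a tower $(Y_j)$. Let $F_j$ be a component through $y$ of its preimage in $Y_j$. Then there are correspondences $R_j\subseteq P_{Y_j}$ of bounded degree with $F_j\subseteq R_j(y)$.
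\end{lem}

\begin{proof}
Let $y'$ be a generic point of $F_j$ over $\overline{k(x)}$, and let $R_j$ be the locus of $[y,y']$ over $k$. Its image $\Sigma\subseteq X\times X$ is independent of $j$. The components of $R_j(y)$ all pass through $y$ and have the same degree as $F_j$. As $Y_j\to X$ is \'etale, there are at most $\mult_x\Sigma(x)$ of them. So the generically \'etale maps $R_j\to\Sigma$ have bounded degree.
\end{proof}

\begin{lem}\label{lem:base}
There are constants $m_0$ and $C$, depending only on $(X,L)$, with the following property. Let $Y$ be a cover, let $\mu\geq1$, and let $B_\mu\subseteq P_Y$ be the common zero scheme of the sections of $H^{m_0}$ which vanish to order at least $\mu$ along $\Delta$. Then every irreducible component of $B_\mu$, with its reduced structure, has degree at most $C\mu^C$.
\end{lem}

\begin{proof}
Let $\pi\colon P_Y\to X\times X$ be the projection. By Lemma \ref{lem:vanishing}, we can choose $m_0\geq1$ such that $\mathcal E=\pi_*H^{m_0}$ is $0$-regular for every $Y$. Let $V\subseteq H^0(\mathcal E)$ be the space of sections in the statement. Its codimension $f$ satisfies
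$$f\leq\sum_{i<\mu}h^0(X,S^i\Omega^1_X\otimes L^{2m_0})\leq C\mu^{2n}.$$
By regularity \cite[\S1.8]{Laz04}, the map $H^0(\mathcal E)\otimes\OO\to\mathcal E$ is surjective, also on the sections of all positive twists, and its kernel is generated by linear relations. The sheaf $\mathcal G=\pi_*(\OO_{B_\mu}\otimes H^{m_0})$ is the cokernel of $V\otimes\mathcal E(-m_0)\to\mathcal E$. Hence $\mathcal G$ is presented by a matrix with $f$ rows whose entries are forms of degree at most $m_0$. Thus its fibres have dimension at most $f$, and the sets $D_i$ where they have dimension at least $i$ are cut out by forms of degree at most $m_0f$.

Let $R$ be a component of $B_\mu$, and let $\zeta$ be the generic point of $\pi(R)$. Over the strict henselisation at $\zeta$, the sheaf $\mathcal G$ has a non-zero direct summand of finite length. Therefore its fibre dimension is strictly smaller at every proper generisation of $\zeta$, and $\pi(R)$ is a component of some $D_i$. The map $R\to\pi(R)$ has degree at most $f$, so the result follows from \eqref{eq:bezout}.
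\end{proof}

For the rest of the section we fix a tower $(Y_j)$, real numbers $\Lambda_j\geq2$, and a proper fibration $E$ of $X$ with fibre dimension $a$.

\begin{dfn}\label{dfn:moderate}
A sequence of numbers is \emph{moderate} if it is bounded by $\Lambda_j^C$ for some $C$. A sequence of correspondences $R_j\subseteq P_{Y_j}$ is \emph{moderate} if the sequence of their degrees is. Let $e$ be the largest integer such that, after passing to a subsequence, there is a moderate sequence of irreducible correspondences $R_j$ of dimension $n+e$ which lie over $\Sigma_E$. We pass to such a subsequence, call $(R_j)$ a \emph{maximal sequence}, and set $Z_j=R_j(y)$.
\end{dfn}

We have $0\leq e\leq a$, and a subsequence of a maximal sequence is maximal. By \eqref{eq:bezout}, a moderate sequence $(R_j')$ remains moderate after intersecting with the preimage of $\Sigma_E$. Hence
\begin{equation}\label{eq:max}
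\dim_y\big(R_j'(y)\cap (Y_j)_E(y)\big)\leq e\quad\text{for }j\gg0.
\end{equation}

The following is a version, with degree bounds, of the construction of quotients by families of cycles \cite{Cam94,Kol93}.

\begin{pro}\label{pro:fibration}
Let $(R_j)$ be a maximal sequence.
\begin{enumerate}
\item[\rm (i)] For $j\gg0$, the set $Z_j$ is irreducible, and there is a proper fibration $E_j\supseteq E$ of $X$ such that $Z_j$ is a connected component of $(Y_j)_{E_j}(y)$. The image of $R_j$ in $X\times X$ is $\Sigma_{E_j}$.
\item[\rm (ii)] Let $(R_j')$ be a moderate sequence of correspondences. For $j\gg0$, every connected closed subset of $R_j'(y)\cap (Y_j)_E(y)$ which contains $y$ is contained in $Z_j$.
\end{enumerate}
\end{pro}

\begin{proof}
By \eqref{eq:composition}, we may take $j$ so large that \eqref{eq:max} holds for $R_j\circ R_j$ and $R_j\circ R_j'$. We drop the index $j$.

\medskip

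\emph{Step 1.} Let $Z$ be a component of $R(y)$, and let $y'$ be a generic point of $Z$ over $\overline{k(y)}$. Since $y\in Z$, the point $y'$ is generic on $Y$. Let $Z'$ be any component of $R(y')$, and let $y''$ be a generic point of $Z'$ over $\overline{k(y,y')}$. The locus of $y''$ over $\overline{k(y)}$ contains $Z'$, hence $y'$, and hence $Z$. It is contained in $(R\circ R)(y)\cap Y_E(y)$, so it equals $Z$ by \eqref{eq:max}. Thus $Z'=Z$. Therefore $R(y')=Z$ is irreducible, and so is $R(y)$.

The field of definition $k(Z)$ of $Z$ lies in the perfect closure of $k(y')$, and $y'$ is generic on $Z$ over $\overline{k(Z)}$. Hence $k(y')\cap\overline{k(Z)}$ defines a fibration $\widetilde E$ of $Y$ whose fibre through the generic point $y'$ is $R(y')$.

\medskip

\emph{Step 2.} By flattening \cite{RG71}, there is a projective model $B$ of $\widetilde E$ such that the closure $\Gamma\subseteq Y\times B$ of the graph of $Y\dashrightarrow B$ is flat over $B$. Let $q_1\colon\Gamma\to Y$ and $q_2\colon\Gamma\to B$ be the projections, and let $b$ be the image of $y$ in $B$. The generic fibre of $q_2$ is geometrically irreducible, so $\Gamma\times_B\Gamma$ is irreducible. Hence its image in $P_Y$ is $R$.

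Let $A\subseteq R'(y)\cap Y_E(y)$ be a connected closed set containing $y$. The fibres of $q_1$ are connected by Zariski's main theorem, so $q_2(q_1^{-1}A)$ is connected and contains $b$. Suppose that it contains a curve $B'$ through $b$. By flatness, $q_2^{-1}(B')$ has dimension $e+1$ at the point $(y,b)$, near which $q_1$ is an isomorphism. But
$$q_1(q_2^{-1}B')\subseteq\bigcup_{y'\in A}R(y')\subseteq(R\circ R')(y)\cap Y_E(y),$$
which contradicts \eqref{eq:max}. Hence $q_2(q_1^{-1}A)=\{b\}$, and so $A\subseteq Z$. This proves (ii).

\medskip

\emph{Step 3.} Apply Step 2 with $R'=R$ and $A=Z$. Then $q_1$ has finite fibres over $Z$, so it is an isomorphism over a neighbourhood of $Z$, and $Z$ is mapped to $b$. Thus $\widetilde E$ is proper. It is stable under the Galois group, because it is determined by $R$. The translates of $Z$ are fibres of $\widetilde E$, so they are pairwise equal or disjoint. Now $\widetilde E\cap k(X)$ has the properties required in (i).
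\end{proof}

Assume now that $k$ has characteristic zero or that $E=k$, so that $Y_E(y)$ is smooth. For positive integers $m$ and $t$, let $r_Y(m,t)$ be the rank of the restriction map
$$H^0(Y_\Omega,L^m)\to L^m\otimes\OO_{Y_E(y)}/\mathfrak m_y^{tm},$$
and set
$$\vol_Y(t)=\limsup_{m\to\infty}\frac{r_Y(m,t)}{m^a}.$$

\begin{pro}\label{pro:lower}
If $(t_j)$ is a moderate sequence of positive integers, then
$$\vol_{Y_j}(t_j)\geq\frac{t_j^{\,a-e}}{2^a\,a!}\quad\text{for }j\gg0.$$
\end{pro}

\begin{proof}
We drop the index $j$, and set $\mu=m_0(t+1)$. By Lemma \ref{lem:base} and \eqref{eq:max}, the set $B_\mu(y)\cap Y_E(y)$ has dimension at most $e$ at $y$ for $j\gg0$. Choose general sections $\lambda_1,\dots,\lambda_e\in H^0(X_\Omega,L)$ vanishing at $x$, and a section $\lambda_0$ not vanishing at $x$. Let $M$ be the component through $y$ of $Y_E(y)\cap\{\lambda_1=\dots=\lambda_e=0\}$. Then $M$ is smooth of dimension $a-e$ at $y$, and $y$ is isolated in $M\cap B_\mu(y)$.

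Consequently, for every irreducible curve $D\subseteq M$ through $y$, there is a section of $L^{m_0}$ which vanishes to order at least $\mu$ at $y$ and is non-zero on $D$. Thus $L\cdot D\geq(t+1)\mult_yD$. If $\dim M>0$, it follows that $L$ minus $t$ times the exceptional divisor is ample on the blowup of $M$ at $y$, see \cite[\S5.1]{Laz04}. In any case, Serre vanishing shows that
$$H^0(Y_\Omega,L^m)\to L^m\otimes\OO_M/\mathfrak m_y^{tm}$$
is surjective for $m\gg0$. Choose sections $s_i$ which map to a basis.

Consider the sections $\lambda_0^{m-|\beta|}\lambda_1^{\beta_1}\cdots\lambda_e^{\beta_e}s_i$ of $L^{2m}$, where $|\beta|\leq m$. They are linearly independent on $Y_E(y)$ modulo $\mathfrak m_y^{(t+1)m}$. Indeed, $\lambda_1,\dots,\lambda_e$ are part of a system of local coordinates, and it suffices to look at the terms of a relation with the smallest $|\beta|$. Since $(t+1)m\leq 2tm$, we obtain $r_Y(2m,t)\geq(tm)^{a-e}m^e/a!$.
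\end{proof}

\section{The determinant estimate}\label{sec:det}

Let $K$ be a number field, or the function field of a curve over an algebraically closed field. Let $v$ be a non-archimedean place of $K$, with valuation ring $O$ and uniformiser $\varpi$. We extend $v$ to $\overline K$, and denote by $O^{\rm sh}\subseteq\overline K$ the strict henselisation. Let $\XX\subseteq\PS^M_O$ be smooth and projective over $O$, with geometrically connected fibres of dimension $n$, and let $L=\OO(1)$. Denote by $X$ and $X_0$ its geometric generic and special fibres.

\begin{dfn}
A cover $Y\to X$ is \emph{stable} if
\begin{enumerate}
\item[(a)] its degree is invertible in $K$,
\item[(b)] it is isomorphic over $X$ to each of its conjugates under $\mathrm{Aut}(\overline K/K)$, and
\item[(c)] it is the geometric generic fibre of a cover $\YY\to\XX_{O^{\rm sh}}$.
\end{enumerate}
We denote by $Y_0$ the special fibre of $\YY$, which is a cover of $X_0$.
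\end{dfn}

\begin{dfn}
A \emph{lifted fibration} of relative dimension $a$ is a triple $(E,E_0,u)$. Here $E$ and $E_0$ are proper fibrations of $X$ and $X_0$ with fibre dimension $a$, and $u=(u_1,\dots,u_{n-a})$ are elements of $E$ defined over $K$. We require that the $u_i$ are regular on $\XX$ along the fibre of $E_0$, and that their reductions $\bar u_i$ form a transcendence basis of $E_0$.
\end{dfn}

The constant fields give the \emph{trivial} lifted fibration, with $a=n$. When $K$ is a function field, we only consider this one.

For a stable cover $Y$, let $N(Y)$ be the degree over $X_E(x)$ of a component of $Y_E(y)$. Set $\Lambda(Y)=2+\log N(Y)$ if $K$ is a number field, and $\Lambda(Y)=2$ otherwise. The function $\vol_Y$ is taken with respect to $E$.

\begin{thm}\label{thm:upper}
Let $(E,E_0,u)$ be a lifted fibration. There is a constant $C$ with the following property. Let $Y$ be a stable cover, and let $\bar y$ be a generic point of $Y_0$. Let $E_0'\supseteq E_0$ be a proper fibration of $X_0$, and let $z=(z_1,\dots,z_c)$ be a transcendence basis of $E_0'$ over $E_0$. Let $W$ be the connected component through $\bar y$ of the subscheme
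$$\{\bar u=\bar u(\bar y),\ z=z(\bar y)\}$$
of $(Y_0)_\Omega$. Then
$$\vol_Y(t)\leq C\,\Lambda(Y)^{c+1}\,t^c\deg W\quad\text{for all }t\geq1.$$
\end{thm}

Here $W$ is a projective scheme of dimension $a-c$, and its degree is counted with multiplicities.

\begin{proof}
Write $N=N(Y)$ and $\Lambda=\Lambda(Y)$. The constants $C$ below are independent of $Y$, $W$, $t$ and $m$. The integer $m$ is always large in terms of $Y$ and $t$.

\medskip

\emph{Step 1.} Choose rational functions $\tau=(\tau_1,\dots,\tau_a)$ over $K$ such that $(u,\tau)$ is a separating transcendence basis of $K(X)$ whose reductions are algebraically independent. The substitution $\tau\mapsto\tau+\xi$, with $u$ fixed, defines a Taylor map $T$ on $\overline K(u,\tau)$, and hence on $\overline K(Y)$. Let $x_0,\dots,x_M$ be the homogeneous coordinates, where $x_0$ is non-zero on $X_0$. Fix a non-zero polynomial $g\in K[u,\tau]$ such that an open subset of $X\setminus\{x_0=0\}$ is finite and \'etale over $\{g\neq0\}\subseteq\mathbb A^n$.

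The module $\bigoplus_m H^0(\YY,L^m)$ is finitely generated over $O^{\rm sh}[x_0,\dots,x_M]$. Fix homogeneous generators, and let $r=r_Y(m,t)$. The functions $\tau$ are local coordinates on $Y_E(y)$ at $y$. Hence there are sections $s_1,\dots,s_r$ of $L^m$, each a monomial times one of the generators, and multi-indices $\alpha_1,\dots,\alpha_r$ with $|\alpha_i|<tm$, such that
$$w=\det\big(\partial^{[\alpha_i]}(s_l/x_0^m)\big)_{1\leq i,l\leq r}\neq0\quad\text{in }\overline K(Y).$$

\medskip

\emph{Step 2.} We claim that for every integer $h\geq1$,
\begin{equation}\label{eq:local}
\ord_{Y_0}(w)\geq hr-\ell_h-Ctmr,\qquad\text{where }\ \ell_h=h^{c+1}h^0(W,L^m).
\end{equation}
We prove this for arbitrary sections $s_l\in H^0(\YY,L^m)$.

Let $A\supseteq O^{\rm sh}$ be a complete discrete valuation ring with uniformiser $\varpi$ and residue field $\Omega$, and lift $\bar y$ to $y\in\YY(A)$. The order of a rational function along $Y_0$ is then the valuation of its value at $y$. Let $\Phi$ be the subscheme $\{u=u(y)\}$ of a neighbourhood of $W$ in $\YY_A$, and let $I$ be the ideal of $W$ in $\Phi$.

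The scheme $\YY_A$ is regular. The functions $u-u(y)$, $\varpi$ and local lifts of $z-z(\bar y)$ cut out $W$ in the expected dimension, so they form a regular sequence. Hence $I^i/I^{i+1}=S^i(I/I^2)$, and there is an exact sequence
$$0\to\OO_W\xrightarrow{\ \varpi\ }I/I^2\to\OO_W^{\oplus c}\to0.$$
Thus $\OO_\Phi/I^h$ has a filtration with $\binom{h+c}{c+1}\leq h^{c+1}$ graded pieces, all isomorphic to $\OO_W$. It follows that $H^0(L^m\otimes\OO_\Phi/I^h)$ has length at most $\ell_h$.

The valuation $\ord_{Y_0}$ is unramified over $\ord_{X_0}$. By Lemma \ref{lem:radius}(i) and (ii), the map $T$ has radius $|\varpi|^{C_1-1}$ for it, with an integer $C_1\geq1$ independent of $Y$. Therefore
$$\varphi\mapsto\sum_\alpha(\partial^{[\alpha]}\varphi)(y)\,\varpi^{C_1|\alpha|}\xi^\alpha$$
defines an $A[[\xi]]$-point $\hat y$ of $\Phi$ which is congruent to $y$ modulo $\varpi$. In particular, $\hat y^*I\subseteq\varpi A[[\xi]]$.

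Let $\varepsilon\colon H^0(\YY_A,L^m)\to A^r$ send $s$ to the coefficients of $\xi^{\alpha_1},\dots,\xi^{\alpha_r}$ in $\hat y^*(s/x_0^m)$. Modulo $\varpi^h$, this map factors through $H^0(L^m\otimes\OO_\Phi/I^h)$. So the vectors $\varepsilon(s_l)$ generate a submodule of $A^r$ of colength at least $hr-\ell_h$. Their determinant is $\varpi^{C_1\sum|\alpha_i|}w(y)$, which proves \eqref{eq:local}.

\medskip

\emph{Step 3.} The function $w$ is regular over $\{g\neq0\}$. Consider the valuations of $\overline K(u,\tau)$ given by the irreducible factors of $g$ and by the hyperplane at infinity. They have finitely many extensions to $\overline K(X)$, and $T$ has a positive radius for each of these by Lemma \ref{lem:radius}(i). Every further extension to $\overline K(Y)$ is unramified, because $X$ is projective and $Y\to X$ is \'etale. By Lemma \ref{lem:radius}(ii), the function $w$ has a pole of order at most $Ctmr$ along each of them.

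Let $D=[\overline K(Y):\overline K(u,\tau)]$. Then, for a suitable integer $C_2$, the norm
$$Q=\mathrm{Nm}_{\overline K(Y)/\overline K(u,\tau)}\big(g^{C_2tmr}w\big)$$
is a non-zero polynomial of degree at most $CDtmr$. Its coefficients lie in a finite extension $K'$ of $K$ over which $Y$ and the generators are defined.

\medskip

\emph{Step 4.} For a place $\nu$ of $K$, let $\C_\nu$ be the completed algebraic closure of $K_\nu$. For a $K$-embedding $\sigma\colon K'\to\C_\nu$, let $\|Q^\sigma\|_\nu$ be the largest absolute value of a coefficient of $Q^\sigma$. We claim that
\begin{equation}\label{eq:global}
\frac1D\log\|Q^\sigma\|_\nu\leq tmr\big(c_\nu+2\log^+|N|_\nu^{-1}\big)+c_\nu'\,r\log m.
\end{equation}
Here $c_\nu,c_\nu'\geq0$ vanish for almost all $\nu$. The $c_\nu$ are independent of $Y$, $t$ and $m$, and the $c_\nu'$ are independent of $m$.

If $\nu$ is archimedean, fix a closed polydisc in $\{g\neq0\}$. All $D$ branches of $s_l^\sigma/x_0^m$ are holomorphic on it, and bounded by $C^m$ times a constant depending on $Y$. Cauchy's inequalities then bound the entries of $w^\sigma$ on a smaller polydisc. The coefficients of $Q^\sigma$ are at most $C^{\deg Q}$ times its maximum on that polydisc. Since $\log r!\leq ar\log(tm)$, we get \eqref{eq:global}.

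If $\nu$ is non-archimedean, then $\|\cdot\|_\nu$ is the Gauss norm on $\C_\nu(u,\tau)$, for which $T$ has radius $1$. The left-hand side of \eqref{eq:global} is the average of $\log|g^{C_2tmr}w^\sigma|$ over the extensions of this norm to $\C_\nu(Y^\sigma)$, weighted by their local degrees. Let $E_1$ be the algebraic closure of $\C_\nu(u)$ in $\C_\nu(Y^\sigma)$, and consider the fields
$$\C_\nu(u,\tau)\subseteq\C_\nu(X)\subseteq\C_\nu(X)E_1\subseteq\C_\nu(Y^\sigma).$$
The first extension does not depend on $Y$, and it is unramified for almost all $\nu$. The second is generated by elements fixed by $T$. The third is Galois of degree $N$. By Lemma \ref{lem:radius}, the map $T$ has radius $\varrho_\nu|N|_\nu^2$ on $\C_\nu(Y^\sigma)$, where $\varrho_\nu\leq1$ is independent of $Y$ and equals $1$ for almost all $\nu$. For almost all $\nu$, the functions $g$ and $x_i/x_0$ have absolute value at most $1$, and so do the dehomogenised generators. This proves \eqref{eq:global}.

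\medskip

\emph{Step 5.} Now let $\nu=v$. By the choice of $\tau$, the valuation along $X_0$ is one of the extensions of the Gauss norm to $\C_v(X)$. Since $Y$ is stable, we can identify $Y^\sigma$ with $Y_{\C_v}$ for every $\sigma$. The valuation along $Y_0$ then has weight at least $1/[K(X):K(u,\tau)]$ in the average above.

After multiplication by a non-zero scalar independent of $m$, the sections $s_l^\sigma$ are combinations of sections on $\YY$ with integral coefficients in $\C_v$. The determinant is multilinear, so \eqref{eq:local} holds for every $w^\sigma$, with a larger constant $C$. Thus, after enlarging $c_v$, we may subtract $(hr-\ell_h)/C$ from the right-hand side of \eqref{eq:global} at $v$, for all $\sigma$.

Average \eqref{eq:global} over $\sigma$ and sum over $\nu$, with the weights of the product formula. Since $Q$ has a non-zero coefficient, the sum of the left-hand sides is non-negative. The terms $\log^+|N|_\nu^{-1}$ add up to a fixed multiple of $\log N$ if $K$ is a number field, and to $0$ otherwise. We obtain a constant $C_3$ such that
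$$hr-\ell_h\leq C_3\Lambda\,tmr\quad\text{for all }h\geq1\text{ and }m\gg0.$$
Taking $h=\lceil(C_3+1)\Lambda\rceil tm$ gives
$$r\leq C\Lambda^{c+1}(tm)^c\,h^0(W,L^m).$$
As $\dim W=a-c$, the theorem follows on dividing by $m^a$ and letting $m\to\infty$.
\end{proof}

\section{Specialisation}\label{sec:spec}

We keep the notation of Section \ref{sec:det}. All the results of the introduction follow from the next theorem.

\begin{thm}\label{thm:main}
Let $(Y_j)$ be a tower of stable covers of $X$. Then the Shafarevich dimension of $X$ for this tower equals that of $X_0$ for the tower $(Y_{j,0})$.
\end{thm}

\begin{proof}
Let $\bar x$ be a generic point of $X_0$, and let $F\ni\bar x$ be a subvariety as in Lemma \ref{lem:special}(ii). By Lemma \ref{lem:special}(i), it suffices to find a subvariety with finite monodromy and of dimension at least $\dim F$ through a generic point of $X$.

As in Step 2 of the proof of Theorem \ref{thm:upper}, we lift $\bar x$ to a point $x$ with values in a complete discrete valuation ring $A$. This gives a generic point of $X$. We choose compatible $A$-points $y$ above $x$ on the covers, with reductions $\bar y$. We may replace $K$ by a finite extension, and the tower by a subsequence, whenever we wish.

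\medskip

\emph{Step 1.} Let $(E,E_0,u)$ be a lifted fibration of relative dimension $a$ such that the fibre of $E_0$ contains $F$; the trivial one is an example. Set $\Lambda_j=\Lambda(Y_j)$. Choose a maximal sequence $(R_j)$ for $(X,E)$, of dimension $n+e$. Then choose a maximal sequence $(R_{j,0})$ for $(X_0,E_0)$, of dimension $n+e_0$. Proposition \ref{pro:fibration} gives varieties $Z_j$ and $Z_{j,0}$, and proper fibrations $E_j\supseteq E$ and $E_{j,0}\supseteq E_0$. By Lemma \ref{lem:bounded} and Proposition \ref{pro:fibration}(ii), the fibre of $E_{j,0}$ contains $F$ for $j\gg0$.

We claim that
\begin{equation}\label{eq:compare}
\dim F\leq e_0\leq e.
\end{equation}
The first inequality has just been shown. Apply Lemma \ref{lem:equations} to $E_0\subseteq E_{j,0}$, and let $W_j$ be the resulting scheme in Theorem \ref{thm:upper}. It is supported on $Z_{j,0}$, and it is \'etale over the scheme in Lemma \ref{lem:equations}. Hence the sequence $\deg W_j$ is moderate. For every moderate sequence $(t_j)$ and for $j\gg0$, Proposition \ref{pro:lower} and Theorem \ref{thm:upper} give
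$$t_j^{\,a-e}\leq C\Lambda_j^{n+1}\,t_j^{\,a-e_0}\deg W_j.$$
If $e_0>e$, this fails for $t_j=\lceil\Lambda_j^{C'}\rceil$ with $C'$ large. This proves \eqref{eq:compare}.

\medskip

\emph{Step 2.} Assume that $K$ is a function field. Then moderate means bounded, so the $R_j$ have bounded degree. We claim that their images $\Sigma_{E_j}$ in $X\times X$ are eventually constant. Otherwise, for every $j$ we can choose $j'>j$ with $\Sigma_{E_{j'}}\neq\Sigma_{E_j}$. The images $R_j'\subseteq P_{Y_j}$ of the $R_{j'}$ form a moderate sequence of irreducible correspondences of dimension $n+e$. By Proposition \ref{pro:fibration}(ii), we have $R_j'=R_j$ for $j\gg0$, which is a contradiction.

So the $Z_j$ lie over a single subvariety through $x$, of dimension $e$, and this subvariety has finite monodromy. We conclude by \eqref{eq:compare}.

\medskip

\emph{Step 3.} From now on $K$ is a number field. Choose the lifted fibration in Step 1, over some finite extension of $K$, so that $a$ is minimal. If the numbers $N(Y_j)$ are bounded, then $X_E(x)$ has finite monodromy and dimension $a\geq\dim F$, and we are done.

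Assume that $N(Y_j)\to\infty$. Then this sequence is not moderate, and therefore $e<a$. We derive a contradiction by showing that, for a fixed $j\gg0$, the fields $E_j$ and $E_{j,0}$ are part of a lifted fibration.

After a finite extension of $A$, we may assume that $Z_j$ is defined over its fraction field. Let $\ZZ\subseteq(\YY_j)_A$ be the closure of $Z_j$. Its special fibre $\ZZ_0$ is connected, has pure dimension $e$ and contains $\bar y$. On $\ZZ$ we have $u=u(y)$ wherever $u$ is regular. The complete set $(Y_{j,0})_{E_0}(\bar y)$ is open in $\{\bar u=\bar u(\bar y)\}$, so its intersection with $\ZZ_0$ is open and closed in $\ZZ_0$. Hence it contains $\ZZ_0$.

Let $R_j'\subseteq P_{Y_{j,0}}$ be the specialisation of $R_j$. The sequence $(R_j')$ is moderate, and $\ZZ_0\subseteq R_j'(\bar y)$. Thus $\ZZ_0\subseteq Z_{j,0}$ by Proposition \ref{pro:fibration}(ii). Since $Z_{j,0}$ is irreducible of dimension $e_0\leq e$, we conclude that
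\begin{equation}\label{eq:irreducible}
e_0=e\quad\text{and}\quad\ZZ_0=Z_{j,0}\ \text{ as sets.}
\end{equation}

\medskip

\emph{Step 4.} The residue field of the valuation of $\overline K(X)$ along $X_0$ has transcendence degree $n$, and $\overline K(X)$ has transcendence degree $e$ over $E_j$. Hence there are $u_1',\dots,u_{n-e}'\in E_j$ which are units for this valuation and have algebraically independent reductions. We enlarge $K$ and $A$ so that they are defined over $K$.

The polar divisor of $u_i'$ on the regular scheme $\XX$ is Cartier, and it does not contain $\bar x$. Its pullback to $\ZZ$ does not meet the generic fibre, since $E_j$ is proper. So its support is a union of components of $\ZZ_0$ which do not contain $\bar y$. By \eqref{eq:irreducible}, it is empty.

Therefore the $u_i'$ are regular on $\XX$ along the fibre of $E_{j,0}$. Their reductions are constant on this complete variety, so they belong to $E_{j,0}$ and form a transcendence basis of it. Thus $(E_j,E_{j,0},u')$ is a lifted fibration of relative dimension $e<a$, and the fibre of $E_{j,0}$ contains $F$. This contradicts the minimality of $a$.
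\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:C}]
In Theorem \ref{thm:C}, replace $\XX$ by a finite \'etale cover and $S$ by the Stein factorisation. We may then assume that $G$ is pro-$\LL$. In both theorems we may assume that $S$ is affine and integral. In Theorem \ref{thm:A}, the family descends to a finitely generated subring. It therefore suffices to prove the following: if $S$ is integral and of finite type over $\Z$ or over a field, then the Shafarevich dimension is the same at all points of $S$ whose residue characteristic is not in $\LL$.

Let $O\subseteq K$ be as in Section \ref{sec:det}, with residue characteristic not in $\LL$, and let $\Spec O\to S$ be a morphism. We claim that the Shafarevich dimensions at the two points of $\Spec O$ agree.

In Theorem \ref{thm:A}, take the tower defined by a basis of open characteristic subgroups of the pro-$\LL$ fundamental group of the geometric generic fibre. These covers are isomorphic to their conjugates. By \cite[Exp.~X]{SGA1}, they extend over $O^{\rm sh}$ and define the pro-$\LL$ fundamental group of the special fibre.

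In Theorem \ref{thm:C}, take geometric connected components of the torsors on $\XX_O$ defined by finite quotients of $G$. They extend over $O^{\rm sh}$, and the conjugates of a component are components of the same torsor, hence isomorphic to it. In both cases the covers are stable, and the claim follows from Theorem \ref{thm:main}.

Let $S'$ be an irreducible variety over a field of characteristic not in $\LL$, mapping to $S$. After base change to a large algebraically closed field, any given geometric point of $S'$ can be joined by an irreducible curve to a point lying over the generic point of $S'$. Applying the claim to the local rings of the normalisation of this curve, we see that the Shafarevich dimension is constant on $S'$.

This finishes the proof unless $S$ is flat and of finite type over $\Z$. In that case the Shafarevich dimension is constant on $S_\Q$, and on each irreducible component of $S_{\mathbb F_p}$ for $p\notin\LL$. Such a component contains a closed point of $S$. By flatness, this point is the image of the closed point under a morphism $\Spec O\to S$ with $K$ a number field. We conclude by the claim.
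\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
A finitely generated subgroup of $\mathrm{GL}_r(\C)$ has a normal subgroup of finite index which is residually a finite $\ell$-group, for some prime $\ell$, see \cite[Chapter 4]{Weh73}. Let $X'\to X$ be the cover defined by such a subgroup of the image of the representation. An infinite subgroup of it has infinite image in its pro-$\ell$ completion, so $\sd_{\{\ell\}}(X')=\dim X$.

The cover spreads out to a finite \'etale map $\XX'\to\XX_{S'}$ between smooth projective families with geometrically connected fibres. Here $S'$ is integral and of finite type over $\Z[1/\ell]$, and $S'\to S$ is dominant. By Theorem \ref{thm:A}, all geometric fibres of $\XX'\to S'$ have generically large fundamental group. So do those of $\XX$ over the image of $S'$, which contains a dense open subset of $S$. Finally, a uniruled variety has a rational curve through its geometric generic point, and $\PS^1$ is simply connected.
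\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
A polarisable integral variation of Hodge structure on a smooth projective variety has finite monodromy if and only if its period map is constant. One direction is the theorem of the fixed part \cite{Gri70}. The other holds because a discrete subgroup of a compact group is finite. Applying this to resolutions of subvarieties gives $\sd(\XX_\C,R^ig_*\Q_\ell)=d$. Now use Theorem \ref{thm:C} over $S[1/\ell]$.
\end{proof}

\section{Two examples}\label{sec:ex}

The first example is a quasi-hyperelliptic surface in the sense of \cite{BM76}. It shows that Theorem \ref{thm:A} fails for the full \'etale fundamental group.

\begin{exa}\label{exa:wild}
Let $O$ be the ring of Witt vectors of $\overline{\mathbb F}_2$. Let $\mathcal E$ be an elliptic curve over $O$ with ordinary reduction, so that $\mu_2\subseteq\mathcal E$. Let $q$ be a binary quartic form with unit discriminant, and let $\mathcal C\to\PS^1_O$ be the double cover $y^2=q$, with $\mu_2$ acting on $y$. The diagonal action of $\mu_2$ on $\mathcal E\times\mathcal C$ is free. Let $\XX$ be the quotient.

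Over $\{q\neq0\}$, the map $\XX\to\PS^1_O$ is an $\mathcal E$-torsor. Near $\{q=0\}$, the curve $\mathcal C$ is smooth over $O$, and hence so is $\XX$, by faithful flatness of the quotient map. Thus $\XX$ is smooth and projective over $O$.

Its geometric generic fibre is an \'etale quotient of an abelian surface, so its fundamental group is generically large. In characteristic $2$, the map $\mathcal C\to\PS^1$ is purely inseparable. Hence the special fibre is covered by rational curves, and its fundamental group is not generically large.
\end{exa}

The second example shows that Theorem \ref{thm:C} has no local version, which explains the role of the product formula.

\begin{exa}\label{exa:local}
Let $\mathcal A$ be an abelian scheme over $\C[[t]]$ whose geometric generic fibre is a simple abelian surface, and whose special fibre is a product $E_1\times E_2$ of elliptic curves. Let $\rho$ be the projection from $\pi_1(\mathcal A)=\pi_1(E_1\times E_2)$ to the $\ell$-adic Tate module of $E_1$. On the special fibre, the Shafarevich dimension of $\rho$ is $1$. Every curve on the geometric generic fibre generates it, so the fundamental group of its normalisation has open image. There the Shafarevich dimension is $2$.
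\end{exa}

\end{document}
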